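\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem*{theo}{Theorem}
\theoremstyle{definition}
\newtheorem{exm}[subsection]{Example}
\newtheorem{rem}[subsection]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathcal A}}
\newcommand{\X}{{\mathcal X}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Aomoto--Betti Numbers of Complex Arrangements}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Orlik--Solomon algebra of a complex hyperplane arrangement $\A$ determines, for each prime $p$, an Aomoto--Betti number $\beta_p(\A)$. This number bounds the multiplicities of the eigenvalues of $p$-power order of the monodromy on the first homology of the Milnor fiber. We show that $\beta_p(\A)=0$ for every prime $p\ge 7$ and every arrangement of rank at least three. The numbers $\beta_2$ and $\beta_5$ vanish from rank four on, and $\beta_3$ vanishes from rank five on. These thresholds are sharp, except possibly for $p=5$. It follows that the conjecture of Papadima and Suciu~\cite{PS} holds in rank at least five, at all primes other than $3$ in rank four, and at all primes $p\ge7$ in rank three. We also obtain restrictions on torsion in the homology of the Milnor fiber.
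\end{abstract}

\maketitle

\section*{Introduction}

A central arrangement $\A$ of $n$ complex hyperplanes is the zero set of a product $Q$ of $n$ pairwise non-proportional linear forms. Its rank is the dimension of the span of these forms. The cohomology ring of the complement $M=\{Q\ne0\}$ is the Orlik--Solomon algebra $A$, which can be read off from the intersection lattice. Much less is known about the Milnor fiber $F=\{Q=1\}$. The monodromy of $F$ acts on $H_1(F;\Q)$ with characteristic polynomial
\[
(t-1)^{n-1}\prod_{d>1}\Phi_d(t)^{e_d(\A)},
\]
where $\Phi_d$ is the $d$th cyclotomic polynomial, and $e_d(\A)=0$ unless $d$ divides $n$. A long-standing problem is to find the exponents $e_d(\A)$ from the lattice. (We refer to \cite{OT} for background on arrangements.)

The main combinatorial tool for this purpose is resonance in positive characteristic. Let $\sigma$ be the sum of the standard generators of $A$. Multiplication by $\sigma$ makes $A\otimes\F_p$ into a cochain complex, and the \emph{Aomoto--Betti number} of $\A$ at the prime $p$ is
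\[
\beta_p(\A)=\dim_{\F_p}H^1(A\otimes\F_p,\sigma).
\]
By work of Cohen and Orlik~\cite{CO} and of Papadima and Suciu~\cite{PSss}, one has $e_{p^s}(\A)\le\beta_p(\A)$ for all $s\ge1$. Papadima and Suciu~\cite{PS} conjectured that an arrangement of rank at least three satisfies
\begin{equation}
\label{eq:conj}
e_2=e_4=\beta_2,\qquad e_3=\beta_3,\qquad e_{p^s}=0\ \text{ for all other prime powers } p^s.
\tag{$*$}
\end{equation}
Yoshinaga~\cite{Yo} showed that this can fail in rank three. His icosidodecahedral arrangement has $\beta_2\ne0$ and $e_2=0$, and the difference appears as $2$-torsion in $H_1(F;\Z)$.

Thus $\beta_p$ detects torsion as well as eigenvalues, and one would like to know for which primes, and in which ranks, it can be non-zero. In rank at least three, it has been shown to vanish for $p\ge5$ for graphic arrangements~\cite{MP} and for complex reflection arrangements~\cite{MPP}. No argument valid for all matroids can give such a result: the affine geometries over $\F_p$, for $p$ odd, have $\beta_p\ne0$ in every rank at least two. We prove:

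\begin{theo}
Let $\A$ be a central complex hyperplane arrangement, and let $p$ be a prime. If $\beta_p(\A)\ne0$, then
\[
\rank\A\le
\begin{cases}
2&\text{if } p\ge7,\\
3&\text{if } p=2 \text{ or } p=5,\\
4&\text{if } p=3.
\end{cases}
\]
\end{theo}

For each $p\ne5$ the bound is attained, see Example~\ref{exm:sharp}. One case of the problem is left open: we do not decide whether $\beta_5$ can be non-zero in rank three.

The theorem establishes \eqref{eq:conj} for all arrangements of rank at least five. It also gives the part of \eqref{eq:conj} that concerns powers of $p$, for $p\ne3$ in rank four and for $p\ge7$ in rank three. In the same ranges, the monodromy fixes no non-zero $p$-torsion element of $H_1(F;\Z)$. The proof shows in addition that, over any field, a resonant pair of degree one elements is supported on a subarrangement of rank at most five. In characteristic zero, this is due to Pereira and Yuzvinsky~\cite{PY}.

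A non-zero class in $H^1(A\otimes\F_p,\sigma)$ colors the hyperplanes so that any two of different colors lie in a rank two flat of multiplicity divisible by $p$. We use the coloring to assign weights to the hyperplanes, and then apply an inequality of Miyaoka--Yau type. Such inequalities are due to Langer~\cite{La} and to de Borbon and Panov~\cite{BP1}. We need a version that takes the colors into account, and derive it from the isotropic position of Barthe~\cite{Ba} and Forster~\cite{Fo}. The delicate case is the one where a single color carries most of the hyperplanes. There, we use the additive structure of the colors as well as the multiplicities.

\section{Modular Resonance and Neighborly Partitions}
\label{sec:res}

In this section we translate the condition $\beta_p(\A)\ne0$ into a statement about colorings, and give the examples that attain the bounds of the theorem.

\subsection{Flats}
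\label{subsec:flats}
Let $\alpha_1,\dots,\alpha_n$ be linear forms defining the hyperplanes of $\A$, and write $[n]=\{1,\dots,n\}$. A \emph{flat} is a subset $Y\subseteq[n]$ that contains every index $i$ for which $\alpha_i$ lies in the span of $\{\alpha_j\mid j\in Y\}$. The dimension of this span is the rank of $Y$. For $i\notin Y$, let $Y+i$ be the smallest flat containing $Y$ and $i$.

Let $L_2$ be the set of rank two flats. Two distinct indices $i,j$ lie in exactly one such flat, $X_{ij}$. If $3\le\ell\le\rank\A$, then restricting the forms to a generic $\ell$-dimensional subspace gives an arrangement of rank $\ell$ in $\C^\ell$ with the same set $L_2$. All of our hypotheses will depend only on $L_2$. So, to exclude all ranks greater than or equal to $\ell$, it suffices to exclude rank $\ell$.

\subsection{Neighborly Partitions}
Consider a partition of $[n]$, whose blocks we think of as colors. A flat $X\in L_2$ is \emph{polychrome} if it meets more than one block. Following Falk~\cite{Fa1}, we call the partition \emph{neighborly} if
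\begin{equation}
\label{eq:neigh}
|X\setminus\pi|\ge2\quad\text{for every polychrome } X\in L_2 \text{ and every block }\pi.
\end{equation}
We always require a neighborly partition to have at least two blocks. Its polychrome flats have at least three elements.

\subsection{Cocycles}
Let $\K$ be a field, and identify $A^1\otimes\K$ with $\K^n$. The space $A^2\otimes\K$ is a direct sum of local pieces indexed by $L_2$, and the Orlik--Solomon boundary map is injective on each piece. Consequently, the product of $\lambda,\mu\in\K^n$ vanishes if and only if
\begin{equation}
\label{eq:local}
\Bigl(\sum_{j\in X}\lambda_j\Bigr)\mu_i=\Bigl(\sum_{j\in X}\mu_j\Bigr)\lambda_i
\quad\text{for all } X\in L_2 \text{ and } i\in X,
\end{equation}
see \cite{Fa2}, \cite{PS}. Taking $\K=\F_p$ and $\lambda=\sigma=(1,\dots,1)$ gives the following well-known criterion.

\begin{lem}
\label{lem:cocycle}
We have $\beta_p(\A)\ne0$ if and only if there is a non-constant function $\eta\colon[n]\to\F_p$ such that
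\begin{equation}
\label{eq:cocycle}
p\text{ divides }|X|\quad\text{and}\quad\sum_{i\in X}\eta_i=0
\end{equation}
for every $X\in L_2$ on which $\eta$ is not constant. The non-empty fibers of such a function form a neighborly partition.
\end{lem}

\begin{proof}
The coboundaries are the constant functions, and \eqref{eq:local} reads $|X|\eta_i=\sum_{j\in X}\eta_j$. This proves the first assertion. If $X$ is polychrome and $c\in\F_p$, then $\eta-c$ is a non-zero function on $X$ with sum zero. So it is non-zero at two or more elements of $X$.
\end{proof}

We call a function $\eta$ as in the lemma a \emph{$p$-coloring}. Adding a constant to a $p$-coloring gives another one, with the same blocks.

\begin{exm}
\label{exm:sharp}
For $p\ge3$, an arrangement of $p$ lines through the origin of $\C^2$ has $\beta_p=p-2$.

The Hessian arrangement has rank three. Its twelve planes fall into four classes of three, and each polychrome flat contains one plane from each class. Giving color $1$ to two classes and color $0$ to the other two defines a $2$-coloring.

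The reflection arrangement of type $\mathrm{D}_4$ has rank four, and hyperplanes $x_i=\pm x_j$. Color such a hyperplane $0$, $1$ or $2$ according as $\{i,j\}$ occurs in $12|34$, $13|24$ or $14|23$. Each polychrome flat consists of one hyperplane of each color, so this is a $3$-coloring.
\end{exm}

\section{An Inequality for Weighted Arrangements}
\label{sec:ineq}

This section contains the only step in which we use that the forms $\alpha_i$ have complex coefficients. Assume that they span a vector space $V$ of dimension $\ell\ge3$.

\subsection{Stable Weights}
Given positive real numbers $w_1,\dots,w_n$, write $w(S)=\sum_{i\in S}w_i$ and $W=w([n])$. The weights are \emph{stable} if
\begin{equation}
\label{eq:stable}
w(Y)<\frac{\rank Y}{\ell}\,W\quad\text{for every flat } Y \text{ with } 0<\rank Y<\ell.
\end{equation}
The next lemma is a form of a theorem of Barthe~\cite{Ba} and Forster~\cite{Fo}. We include the proof for the reader's convenience.

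\begin{lem}
\label{lem:isotropic}
If the weights are stable, there is a Hermitian inner product on $V$ for which the orthogonal projections $P_i$ onto the lines $\C\alpha_i$ satisfy $\sum_i w_iP_i=(W/\ell)\cdot\mathrm{id}$.
\end{lem}

\begin{proof}
Fix a reference inner product, and consider the function
\[
\Psi(g)=\sum_i w_i\log g(\alpha_i,\alpha_i)
\]
on the space of positive definite Hermitian forms $g$ of determinant one. We claim that $\Psi$ tends to $+\infty$ at infinity.

Suppose instead that $\Psi$ is bounded above along a sequence that leaves every compact set. Let $t_1\ge\dots\ge t_\ell$ be the logarithms of the eigenvalues of a term of the sequence. Then $\sum t_k=0$ and $t_1-t_\ell\to\infty$. After passing to a subsequence, the corresponding orthonormal eigenbases converge to a basis $f_1,\dots,f_\ell$. Let $Y_k$ be the set of indices $i$ for which $\alpha_i$ lies in the span of $f_{k+1},\dots,f_\ell$. This is a flat of rank at most $\ell-k$.

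If $i\in Y_{k-1}\setminus Y_k$, then $\alpha_i$ has non-zero $f_k$-coordinate, and so $\log g(\alpha_i,\alpha_i)\ge t_k-O(1)$ along the sequence. Summation by parts gives
\begin{align*}
\Psi(g)&\ge\sum_{k=1}^{\ell}\bigl(w(Y_{k-1})-w(Y_k)\bigr)t_k-O(1)\\
&=\sum_{k=1}^{\ell-1}(t_k-t_{k+1})\Bigl(\frac{\ell-k}{\ell}\,W-w(Y_k)\Bigr)-O(1).
\end{align*}
By \eqref{eq:stable}, the last expression tends to $+\infty$. This contradiction proves the claim.

Hence $\Psi$ attains its minimum at some $g$. Differentiating there, we find that $\sum_i w_i\tr(SP_i)=0$ for every $g$-selfadjoint operator $S$ of trace zero. So $\sum_i w_iP_i$ is a scalar operator, and its trace is $W$.
\end{proof}

\begin{thm}
\label{thm:ineq}
Suppose that the weights are stable. Let $\Pi$ be any partition of $[n]$, let $\X$ be any subset of $L_2$, and let $0<\theta\le1$. Then
\begin{multline*}
\sum_{X\in\X}\Bigl(\frac{w(X)^2}{2}-(1-\theta)\sum_{\pi\in\Pi}w(X\cap\pi)^2-\theta\sum_{i\in X}w_i^2\Bigr)\\
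<\frac1\ell\Bigl(W^2-(1-\theta)\sum_{\pi\in\Pi}w(\pi)^2\Bigr).
\end{multline*}
\end{thm}

\begin{proof}
Use the inner product of Lemma~\ref{lem:isotropic}. Put $k_{ij}=\theta$ if $i$ and $j$ lie in the same block, and $k_{ij}=1$ otherwise. For $S\subseteq[n]$, set $T_S=\sum_{i\in S}w_iP_i$ and
\[
E(S)=\sum_{i,j\in S}k_{ij}w_iw_j\tr(P_iP_j)=\tr T_S^2-(1-\theta)\sum_{\pi\in\Pi}\tr T_{S\cap\pi}^2.
\]
Every term of the double sum is non-negative, and the diagonal terms $\theta w_i^2$ are positive. Since two distinct indices lie in at most one member of $\X$,
\[
\sum_{X\in\X}\Bigl(E(X)-\theta\sum_{i\in X}w_i^2\Bigr)<E([n]).
\]

A positive semidefinite operator $T$ of rank at most $k$ satisfies $(\tr T)^2/k\le\tr T^2\le(\tr T)^2$. Now $\tr T_S=w(S)$, the operator $T_X$ has rank two, and $\tr T_{[n]}^2=W^2/\ell$. Therefore
\begin{align*}
E(X)&\ge\frac{w(X)^2}{2}-(1-\theta)\sum_{\pi}w(X\cap\pi)^2,\\
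E([n])&\le\frac{W^2}{\ell}-\frac{1-\theta}{\ell}\sum_\pi w(\pi)^2,
\end{align*}
and the theorem follows.
\end{proof}

\begin{rem}
For $\theta=1$ the partition plays no role, and the inequality is known. With $\ell=3$ and equal weights, it is Langer's inequality (\cite{La}, Proposition~11.3.1) without its linear term. For general weights and dimensions, and for the relation to balanced inner products, see de Borbon and Panov~\cite{BP1}, \cite{BP2}. Isotropic position was applied to Sylvester--Gallai problems by Dvir and Hu~\cite{DH}. We need $\theta<1$ only for the prime $3$.
\end{rem}

\section{Stable Weights from Neighborly Partitions}
\label{sec:stable}

In this section we show that a neighborly partition forces the proper flats to be small. This provides the stable weights that we shall use. Throughout, $\A$ has rank $\ell\ge3$ and carries a neighborly partition.

We make repeated use of one observation. If $Y$ is a flat and $i\notin Y$, then the flats $X_{ij}$, $j\in Y$, are contained in $Y+i$. Each of them meets $Y$ only in $j$, and any two of them meet only in $i$.

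\begin{lem}
\label{lem:equal}
The weights $w_i=1$ are stable.
\end{lem}

\begin{proof}
Let $Y$ be a non-empty proper flat. Since there are at least two colors, we can find $i\notin Y$ and $j\in Y$ of different colors. By \eqref{eq:neigh}, the flat $X_{ij}$ contains an index $i'\ne j$ whose color differs from that of $i$, and $i'\notin Y$. One of the colors of $i$ and $i'$ occurs on at most half of $Y$. Renaming, we may assume that it is the color of $i$. Then at least $|Y|/2$ of the flats joining $i$ to an element of $Y$ are polychrome, and each of these has a third element. Hence $|Y+i|>\frac32|Y|$.

By induction, a flat $Y$ of rank $\ell-c$, with $1\le c<\ell$, has $|Y|<(2/3)^cn$. If $\ell-c\ge2$, then
\[
(2/3)^c\le2/(c+2)\le(\ell-c)/\ell,
\]
so \eqref{eq:stable} holds. For flats of rank one we need $n>\ell$. This is true because the forms in a polychrome flat are linearly dependent.
\end{proof}

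\begin{lem}
\label{lem:unequal}
Let $Z$ be a block, let $R=[n]\setminus Z$, and suppose that $z=|Z|$ is at least $r=|R|$. Let $u,v$ be positive numbers with $\max(u,v)\le\frac35(u+v)$. Then the weights $u/r$ on $R$ and $v/z$ on $Z$ are stable.
\end{lem}

\begin{proof}
By \eqref{eq:neigh}, a rank two flat that meets both $R$ and $Z$ contains at least two elements of $R$. So, for a proper flat $Y$, the observation above gives
\begin{align}
|(Y+i)\cap R|&\ge2\,|Y\cap R|&&\text{if } i\in Z\setminus Y,\label{eq:double}\\
|(Y+i)\cap R|&\ge|Y\cap R|+1+|Y\cap Z|>|Y|&&\text{if } i\in R\setminus Y.\label{eq:grow}
\end{align}
By \eqref{eq:double}, no proper flat contains $R$. By \eqref{eq:grow}, every proper flat therefore has fewer than $r\le z$ elements, and so does not contain $Z$ either.

Now let $Y$ have rank $\ell-c$, with $1\le c<\ell$. Applying \eqref{eq:grow} once, and then \eqref{eq:double} $c-1$ times, we get $|Y|<2^{1-c}r$. Each weight is at most $\frac35W/r$, where $W=u+v$. Thus $w(Y)<\frac65\,2^{-c}W$. It remains to check that $\frac65\,2^{-c}\le(\ell-c)/\ell$. For $c=1$ the right side is at least $2/3$. For $c\ge2$ it is at least $1/(c+1)$, which exceeds $\frac65\,2^{-c}$.
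\end{proof}

\section{Partitions with a Large Block}
\label{sec:large}

In this section we prove the theorem for colorings in which one color occurs on at least half of the hyperplanes.

\subsection{Two Sums}
Let $\A$ have rank $\ell\ge3$, and fix a neighborly partition with a block $Z$ such that $z\ge r$, in the notation of Lemma~\ref{lem:unequal}. Let $\X$ be the set of rank two flats that meet both $R$ and $Z$. For $X\in\X$, write $a=|X\cap R|$ and $b=|X\cap Z|$. Then $a\ge2$ and $b\ge1$, and counting pairs gives
\begin{equation}
\label{eq:pairs}
\sum_{X\in\X}ab=rz.
\end{equation}
Define
\[
S_R=\sum_{X\in\X}\frac{a(a-2)}{2r^2},\qquad S_Z=\sum_{X\in\X}\frac{b(b-2)}{2z^2}.
\]
Apply Theorem~\ref{thm:ineq} with $\theta=1$ to the weights of Lemma~\ref{lem:unequal}. Using \eqref{eq:pairs}, we obtain
\begin{equation}
\label{eq:uv}
S_Ru^2+uv+S_Zv^2<\frac{(u+v)^2}{\ell}
\end{equation}
for $(u,v)=(3,2)$, $(1,1)$ and $(2,3)$. These three choices will handle ranks five, four and three, respectively.

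\begin{prop}
\label{prop:large5}
If $\A$ has a neighborly partition with a block of size at least $n/2$, then $\rank\A\le4$.
\end{prop}

\begin{proof}
Otherwise, we may assume by \ref{subsec:flats} that $\ell=5$. Clearly $S_R\ge0$. By \eqref{eq:pairs}, at most $rz/2\le z^2/2$ flats of $\X$ have $b=1$, and so $S_Z\ge-1/4$. For $(u,v)=(3,2)$, the left side of \eqref{eq:uv} is then at least $5$, while the right side equals $5$.
\end{proof}

\begin{prop}
\label{prop:large4}
Let $p=2$ or $p=5$. If $\A$ has a $p$-coloring with a block of size at least $n/2$, then $\rank\A\le3$.
\end{prop}

\begin{proof}
Otherwise, we may assume that $\ell=4$. Then \eqref{eq:uv}, with $u=v=1$, says that $S_R+S_Z<0$. A flat with $b\ge2$ makes a non-negative contribution to this sum. For $p=2$, condition \eqref{eq:cocycle} forces $b$ to be even. For $p=5$, a flat with $b=1$ has $a\ge4$, and contributes at least $4/r^2-1/(2z^2)>0$. In both cases we have a contradiction.
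\end{proof}

In rank three, we must also bound the number of flats that contain only a few elements of $R$.

\begin{lem}
\label{lem:count}
Suppose that the partition comes from a $p$-coloring with $p\ge5$. Then the number $N$ of flats in $\X$ with $a\le4$ is at most $r^2/4$.
\end{lem}

\begin{proof}
We may assume that $Z$ has color $0$. Group the non-zero colors into pairs $\{c,-c\}$, and let $r_1,r_2,\dots$ be the numbers of elements of $R$ whose colors lie in these groups. Give an unordered pair of elements of $R$ the value $2$ if their colors are opposite, $0$ if their colors are equal, and $1$ otherwise. The total value of all pairs is at most
\[
2\sum_k\frac{r_k^2}{4}+\frac12\Bigl(r^2-\sum_kr_k^2\Bigr)=\frac{r^2}{2}.
\]

By \eqref{eq:cocycle}, the colors on $X\cap R$ have sum zero for each $X\in\X$. If $a=2$, they are opposite. If $a=3$ or $a=4$, they are not all equal, because $p\ge5$, so at least two pairs in $X\cap R$ have different colors. In each case, the pairs in $X\cap R$ have total value at least $2$. No pair lies in two rank two flats, and hence $2N\le r^2/2$.
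\end{proof}

\begin{prop}
\label{prop:large3}
Let $p\ge5$. Suppose that $\A$ has a $p$-coloring with a block of size at least $n/2$, and that every polychrome flat has at least seven elements. Then $\rank\A\le2$.
\end{prop}

\begin{proof}
Otherwise, we may assume that $\ell=3$. Put $\rho=r/z\le1$ and
\[
G(a,b)=\frac{2(a-2)}{b\rho}+\frac{9\rho(b-2)}{2a}.
\]
For $(u,v)=(2,3)$, inequality \eqref{eq:uv} becomes
\begin{equation}
\label{eq:mean}
\sum_{X\in\X}\frac{ab}{rz}\,G(a,b)=4S_R+9S_Z<\frac73.
\end{equation}
By \eqref{eq:pairs}, the left side is a weighted average of the numbers $G(a,b)$. Here $a\ge2$, $b\ge1$ and $a+b\ge7$.

\smallskip
\emph{Case 1: $\rho\ge7/20$.} We show that every $G(a,b)$ exceeds $7/3$.
\begin{itemize}
\item If $a=2$, then $b\ge5$, and $G\ge27\rho/4\ge189/80$.
\item If $a,b\ge3$, then one of them is at least $4$. The inequality of arithmetic and geometric means gives $G\ge6\sqrt{(1-2/a)(1-2/b)}\ge\sqrt6$.
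\item If $b=2$, then $a\ge5$, and $G\ge3/\rho\ge3$.
\item If $b=1$, then $a\ge6$, and $G\ge8-3/4$.
\end{itemize}
This contradicts \eqref{eq:mean}.

\smallskip
\emph{Case 2: $\rho<7/20$.} Define $G'(a,b)=G(a,b)+24/(5ab\rho)$ if $a\le4$, and $G'(a,b)=G(a,b)$ if $a\ge5$. With $t=b\rho$, we have
\[
G'(a,b)=\frac{\kappa_a}{t}+\frac{9t}{2a}\Bigl(1-\frac2b\Bigr),
\]
where $\kappa_2=12/5$, $\kappa_3=18/5$, $\kappa_4=26/5$, and $\kappa_a=2(a-2)$ for $a\ge5$. In particular, $\kappa_a\ge6a/5$ for all $a\ge2$. We claim that $G'(a,b)\ge18/5$.

If $b\ge5$, then
\[
G'\ge\frac{6a}{5t}+\frac{27t}{10a}\ge2\sqrt{\frac65\cdot\frac{27}{10}}=\frac{18}{5}.
\]
If $b\le4$, then $t<7/5$ and $a\ge3$, and there are three possibilities.
\begin{itemize}
\item If $a=3$, then $b=4$ and $G'=18/(5t)+3t/4$. This function decreases on $0<t\le7/5$, so $G'\ge18/7+21/20>18/5$.
\item If $a=4$, then $b\ge3$, and $G'\ge26/7>18/5$.
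\item If $a\ge5$, then $G'\ge30/7-9\rho/10>18/5$.
\end{itemize}
This proves the claim. Averaging over $\X$ and applying Lemma~\ref{lem:count}, we find
\[
\frac{18}{5}\le\sum_{X\in\X}\frac{ab}{rz}\,G'(a,b)=4S_R+9S_Z+\frac{24N}{5r^2}\le4S_R+9S_Z+\frac65.
\]
Thus $4S_R+9S_Z\ge12/5$, again contradicting \eqref{eq:mean}.
\end{proof}

\section{Partitions with Small Blocks}
\label{sec:small}

In this section we treat the remaining colorings, and complete the proof of the theorem. Fix a neighborly partition all of whose blocks have size at most $n/2$. From now on, $\X$ denotes the set of all polychrome flats.

\begin{lem}
\label{lem:squares}
We have $\sum_{X\in\X}|X|^2\ge n^2$.
\end{lem}

\begin{proof}
For each block $\pi$, counting pairs gives
\[
\sum_{X\in\X}|X\cap\pi|\,|X\setminus\pi|=|\pi|(n-|\pi|).
\]
Put $s_\pi=\sum_{X\in\X}|X\cap\pi|^2>0$. If $s_\pi\ge|\pi|^2$ for every block, then
\[
\sum_{X\in\X}|X|^2=\sum_\pi\bigl(s_\pi+|\pi|(n-|\pi|)\bigr)\ge n^2.
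\]
Otherwise, choose a block $\pi$, of size $z$, with $s=s_\pi<z^2$, and let $r=n-z\ge z$. The Cauchy--Schwarz inequality gives $\sum_{X\in\X}|X\setminus\pi|^2\ge r^2z^2/s$. Therefore
\[
\sum_{X\in\X}|X|^2\ge s+2rz+\frac{r^2z^2}{s}=n^2+\frac{(r^2-s)(z^2-s)}{s}\ge n^2.\qedhere
\]
\end{proof}

\begin{prop}
\label{prop:small}
We have $\rank\A\le5$. If every polychrome flat has at least four elements, then $\rank\A\le3$. If every polychrome flat has at least six elements, then $\rank\A\le2$.
\end{prop}

\begin{proof}
Suppose that $\A$ has rank $\ell\ge3$, and let $m\ge3$ be the least size of a polychrome flat. By Lemma~\ref{lem:equal}, we may apply Theorem~\ref{thm:ineq} with $w_i=1$ and $\theta=1$. Together with Lemma~\ref{lem:squares}, this yields
\[
\Bigl(\frac12-\frac1m\Bigr)n^2\le\sum_{X\in\X}\Bigl(\frac{|X|^2}{2}-|X|\Bigr)<\frac{n^2}{\ell}.
\]
So $1/m+1/\ell>1/2$, and all three assertions follow.
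\end{proof}

\begin{prop}
\label{prop:small3}
If the partition comes from a $3$-coloring, then $\rank\A\le4$.
\end{prop}

\begin{proof}
Otherwise, $\A$ has rank five. Let $n_1\le n_2\le n_3$ be the numbers of hyperplanes of the three colors, allowing $n_1=0$. Our assumption on the blocks says that $n_3\le n_1+n_2$. Put
\[
e=n_1n_2+n_1n_3+n_2n_3,\qquad s=n_1^2+n_2^2+n_3^2,\qquad I=\sum_{X\in\X}|X|.
\]
Apply Theorem~\ref{thm:ineq} with $w_i=1$ and $\theta=1/2$. The term indexed by $X$ is the number of unordered pairs of different colors in $X$, minus $|X|/2$. Since $n^2=s+2e$, we get $e-I/2<(s+4e)/10$, that is,
\begin{equation}
\label{eq:lowerI}
6e-s<5I.
\end{equation}

We now bound $I$ from above. By \eqref{eq:cocycle}, the three colors occur in a polychrome flat with multiplicities that are congruent modulo $3$. Fix an index $i$, and let $n'\le n''$ be the sizes of the two color classes that do not contain $i$. Suppose that $k$ of the polychrome flats through $i$ contain all three colors. Then $k\le n'$. In each of the other polychrome flats through $i$, all the multiplicities are divisible by $3$, so at least three elements differ in color from $i$. Hence $i$ lies in at most
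\[
k+\frac{n'+n''-2k}{3}\le\frac{2n'+n''}{3}
\]
polychrome flats. Summing over $i$ gives $3I\le4n_1n_2+3n_1n_3+2n_2n_3$.

Combining this with \eqref{eq:lowerI}, we obtain
\[
-2n_1n_2+3n_1n_3+8n_2n_3-3s<0.
\]
In terms of the non-negative integers $u=n_1+n_2-n_3$, $v=n_2-n_1$ and $w=n_3-n_2$, the left side equals $2v^2+2w^2+5uv+5uw+7vw$. This is a contradiction.
\end{proof}

\subsection{Proof of the Theorem}
Suppose that $\beta_p(\A)\ne0$, and choose a $p$-coloring by Lemma~\ref{lem:cocycle}. The size of each polychrome flat is a multiple of $p$ and is at least three. If some block has size at least $n/2$, the bound on the rank is given by Proposition~\ref{prop:large5} for $p=3$, by Proposition~\ref{prop:large4} for $p=2$ and $p=5$, and by Proposition~\ref{prop:large3} for $p\ge7$. Otherwise, it is given by Proposition~\ref{prop:small3} for $p=3$, and by Proposition~\ref{prop:small} for $p\ne3$.\qed

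\begin{rem}
For $p=5$, Propositions~\ref{prop:large3} and~\ref{prop:small} show that a $5$-coloring in rank three must have a polychrome flat with exactly five elements. Thus $\beta_5(\A)=0$ if $\A$ has rank three and no rank two flat of size five. Our estimates do not exclude such flats. A $5$-net would give a $5$-coloring, but there are no complex $5$-nets, see~\cite{Yu}.
\end{rem}

Two of the propositions above apply to all neighborly partitions. This has a consequence for the whole first resonance variety, in any characteristic.

\begin{cor}
Let $\K$ be a field, and let $\lambda,\mu\in A^1\otimes\K$ be linearly independent elements with $\lambda\mu=0$. Then the hyperplanes for which $(\lambda_i,\mu_i)\ne(0,0)$ form an arrangement of rank at most five.
\end{cor}

\begin{proof}
Color this subarrangement by the points $[\lambda_i:\mu_i]$ of the projective line over $\K$. At least two colors occur. The resulting partition is neighborly, as in \cite{Fa2}. Indeed, the restrictions of $\lambda$ and $\mu$ to a polychrome flat are independent, so both have sum zero by \eqref{eq:local}. Each block is the zero set of a linear combination of $\lambda$ and $\mu$, and this combination must then be non-zero at two or more elements of the flat. Now apply Propositions~\ref{prop:large5} and~\ref{prop:small}.
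\end{proof}

\section{Milnor Fibers}
\label{sec:milnor}

In this section we derive the topological consequences of the theorem.

\subsection{Cyclic Covers}
Let $U=M/\C^*$ be the projectivized complement. Then $M\cong U\times\C^*$ and $H_1(U;\Z)\cong\Z^{n-1}$. The monodromy $h\colon F\to F$ is multiplication by $\exp(2\pi\mathrm{i}/n)$. It generates the deck group of the covering $F\to U$, which is classified by the homomorphism $\pi_1(U)\to\Z/n$ sending each meridian to $1$, see e.g.~\cite{PS}. For a divisor $q$ of $n$, let $U_q=F/\langle h^q\rangle$ be the intermediate cover of degree $q$.

The next lemma is a special case of the estimates in \cite{PSss}. We give a direct proof, since we need the assertion about torsion.

\begin{lem}
\label{lem:cover}
Suppose that $\beta_p(\A)=0$, and let $q$ be a power of $p$ that divides $n$. Then $H_1(U_q;\Z)$ has rank $n-1$ and has no $p$-torsion.
\end{lem}

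\begin{proof}
We may assume that $q>1$. Let $\bar\sigma\in H^1(U;\F_p)$ be the reduction of the classifying homomorphism. Its image under the inclusion $H^*(U;\F_p)\subseteq A\otimes\F_p$ is $\sigma$. So the kernel of cup product with $\bar\sigma$ on $H^1(U;\F_p)$ is one-dimensional.

For $1\le k\le q$, let $\Lambda_k=\F_p[x]/(x^k)$ be the local system on $U$ on which each meridian acts by $1+x$. Then $H^1(U_q;\F_p)\cong H^1(U;\Lambda_q)$. For $k\ge2$, consider the exact sequence
\[
0\longrightarrow\Lambda_{k-1}\xrightarrow{\ x\ }\Lambda_k\longrightarrow\F_p\longrightarrow0.
\]
The invariants of $\Lambda_k$ are spanned by $x^{k-1}$, so the connecting map $H^0(U;\F_p)\to H^1(U;\Lambda_{k-1})$ is injective. The next connecting map, followed by reduction modulo $x$, is cup product with $\pm\bar\sigma$. Its kernel therefore has dimension at most one. It follows that
\[
\dim H^1(U;\Lambda_k)\le\dim H^1(U;\Lambda_{k-1}),
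\]
and hence $\dim H^1(U_q;\F_p)\le n-1$. On the other hand, $\dim H^1(U_q;\Q)\ge n-1$ by transfer. The universal coefficient theorem completes the proof.
\end{proof}

\begin{thm}
\label{thm:milnor}
Let $\A$ be a central complex arrangement and $p$ a prime. Suppose that $\rank\A\ge5$, or that $\rank\A=4$ and $p\ne3$, or that $\rank\A=3$ and $p\ge7$. Then:
\begin{enumerate}
\item $e_{p^s}(\A)=\beta_p(\A)=0$ for all $s\ge1$;
\item the monodromy fixes no non-zero $p$-torsion element of $H_1(F;\Z)$;
\item if $n$ is a power of $p$, then $H_1(F;\Z)$ has rank $n-1$ and has no $p$-torsion.
\end{enumerate}
\end{thm}

\begin{proof}
By the theorem of the Introduction, $\beta_p(\A)=0$. Let $q$ be the largest power of $p$ that divides $n$. The subspace of $H_1(F;\Q)$ fixed by $h^q$ is isomorphic to $H_1(U_q;\Q)$. By Lemma~\ref{lem:cover}, it has the same dimension as the subspace fixed by $h$. This proves (1).

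The order of $h^q$ is prime to $p$. So the submodule of $H_1(F;\Z_{(p)})$ fixed by $h^q$ is isomorphic to $H_1(U_q;\Z_{(p)})$, which is torsion-free. This proves (2). Finally, (3) is the case $q=n$ of the lemma.
\end{proof}

\begin{cor}
The conjecture \eqref{eq:conj} of Papadima and Suciu holds for every complex arrangement of rank at least five. The equalities $e_2=e_4=\beta_2$ hold for every complex arrangement of rank at least four.
\end{cor}

Yoshinaga's example~\cite{Yo} shows that the second assertion does not extend to rank three. We have not addressed the equality $e_3=\beta_3$ in ranks three and four, where both sides can be non-zero.

\end{document}
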